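\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
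\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ol}{\overline}
\newcommand{\cpr}{\rtimes}

\begin{document}
\title{Intermediate C$^*$-algebras and bimodules of C$^*$-diagonals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a C$^*$-diagonal of a C$^*$-algebra $A$, with conditional expectation $E$.
For nuclear $A$, Brown, Exel, Fuller, Pitts and Reznikoff showed that the C$^*$-algebras between $D$ and $A$ correspond to the wide open subgroupoids of the associated groupoid.
We prove that this correspondence holds if and only if for every positive $a\in A$ and $\eps>0$ there is a constant $C$ with $a\leq CE(a)+\eps$.
This condition holds whenever $A$ is exact, and a discrete group is exact precisely when the correspondence holds for all of its free actions.
By contrast, the spectral theorem for $D$-bimodules can fail when $A$ is simple and exact: we construct a linear group $\Lambda$ and an element of $C_r^*(\Lambda)$ which is not in the closed span of the terms of its Fourier series.
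\end{abstract}

\maketitle

\section{Introduction}
A Cartan subalgebra $D$ of an operator algebra $A$ provides coordinates for $A$.
How much of what lies between $D$ and $A$ can be read from these coordinates?
In particular, is an algebra $B$ with $D\subseteq B\subseteq A$ determined by the set of coordinates at which its elements do not all vanish?
For von Neumann algebras it always is, by a theorem of Aoi \cite{Aoi}.

The C$^*$-algebraic question was taken up by Brown, Exel, Fuller, Pitts and Reznikoff \cite{BEFPR}.
Here the coordinates are given by the twist $\Sigma\rightarrow G$ of Kumjian \cite{Kum} and Renault \cite{Ren}.
Isotropy in $G$ is an obstruction (see \cite[Example~5.1]{BEFPR} and \cite{BCF,KU}), so one assumes that $D$ is a C$^*$-diagonal.
The main theorem of \cite{BEFPR} states that if $A$ is nuclear, then $H\mapsto C_r^*(\Sigma_H;H)$ is a bijection from the open subgroupoids $G^{(0)}\subseteq H\subseteq G$ onto the intermediate C$^*$-algebras.
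We call this conclusion the \emph{Galois correspondence}.
It is also proved in \cite{BEFPR} for free actions of discrete groups with the approximation property.

Later work has kept a hypothesis of this kind.
Kennedy and Ursu \cite{KU} treat actions of groups with the approximation property on noncommutative algebras.
Fuller and Karmakar \cite{FK} recover elements of $A$ from their supports using rapid decay and negative definite length functions, and they point out that a failure of inner exactness prevents this.
Anshu, Amrutam and Karmakar \cite{AAK} prove the Galois correspondence for principal groupoids with a Fej\'er property.
These arguments approximate each element of $A$ by means of its own Fourier coefficients, so they apply equally well to $D$-bimodules.
They do not cover the free actions of $\SL_3(\bZ)$, which lacks the approximation property \cite{LdlS}.
(Approximation properties can be avoided when the small algebra is simple, see \cite{KM}, but that is a different situation from ours.)

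In this paper we find the precise hypothesis.
Call the expectation $E\colon A\rightarrow D$ \emph{strongly faithful} if for every positive $a\in A$ and every $\eps>0$ there is $C>0$ with
$$ a\leq C\,E(a)+\eps 1. $$
We show in Theorem~\ref{thm: main} that the Galois correspondence holds for a C$^*$-diagonal if and only if $E$ is strongly faithful.
In Theorem~\ref{thm: exact} we show that $E$ is strongly faithful whenever $A$ is exact.
Thus ``nuclear'' may be replaced by ``exact'' in the theorem of \cite{BEFPR}.
For groups this is best possible: by Theorem~\ref{thm: groups}, a discrete group is exact if and only if the Galois correspondence holds for all of its free actions on compact spaces.
For an individual inclusion, exactness is not necessary (Example~\ref{ex: nonexact}), and simplicity of $A$ is not sufficient (Example~\ref{ex: simple}).

It is then natural to expect that the spectral theorem for bimodules \cite[Theorem~5.7]{BEFPR} also extends to exact groups.
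In the last section we show that it does not.
Theorem~\ref{thm: synthesis} produces a group $\Lambda$ of matrices over $\bF_2[t]$, an element $a\in C_r^*(\Lambda)$, and a function $\phi$ in the Fourier algebra $A(\Lambda)$, such that $a$ and $\phi$ have disjoint supports and $\langle a,\phi\rangle=1$.
This gives a C$^*$-diagonal in a simple exact C$^*$-algebra whose intermediate algebras are determined by their supports, but whose bimodules are not.
It also gives a Cartan pair of von Neumann algebras for which the spectral theorem for weak$^*$-closed bimodules, formulated by Muhly, Saito and Solel \cite{MSS}, fails.
Finally, $\phi$ is not in the closure of $\phi A(\Lambda)$.
The question of whether this can happen in a Fourier algebra goes back to Eymard \cite{Eym}; see also \cite{KL}.
We know of no earlier example.
We do not decide whether the spectral theorem for bimodules fails for \emph{every} group without the approximation property.

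\section{Preliminaries}
Throughout, $\Sigma\rightarrow G$ is a twist over a locally compact Hausdorff \'etale groupoid with unit space $X$.
No countability assumption is made.
In Sections~\ref{sec: criterion} and~\ref{sec: exact} we write $A=C_r^*(\Sigma;G)$ and $D=C_0(X)$.
Elements of $A$ are viewed as continuous sections of the associated line bundle over $G$, and $E\colon A\rightarrow D$ is restriction to $X$.

Recall that a \emph{Cartan subalgebra} is a regular maximal abelian subalgebra which contains an approximate identity and is the range of a faithful conditional expectation.
It is a \emph{C$^*$-diagonal} if its pure states extend uniquely.
By \cite{Kum,Ren,Raad}, C$^*$-diagonals are exactly the inclusions $D\subseteq A$ as above with $G$ principal.

Let $\lambda$ be the faithful representation of $A$ by left convolution on the Hilbert space $\cH$ of square-summable sections over $G$.
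Choosing a unit vector in each fibre gives an orthonormal basis $(\delta_\gamma)_{\gamma\in G}$ of $\cH$.
The matrix entry $\langle\lambda(a)\delta_\eta,\delta_\gamma\rangle$ vanishes unless $s(\gamma)=s(\eta)$, and in that case
\begin{equation}\label{eq: entries}
|\langle\lambda(a)\delta_\eta,\delta_\gamma\rangle|=|a(\gamma\eta^{-1})|,
\qquad
\langle\lambda(a)\delta_\gamma,\delta_\gamma\rangle=E(a)(r(\gamma)).
\end{equation}

\begin{notation}
Let $\cN$ be the set of $n\in C_c(\Sigma;G)$ whose closed support lies in an open bisection.
It is closed under products and adjoints, and it spans $C_c(\Sigma;G)$.
A subgroupoid $H\subseteq G$ is \emph{wide} if it contains $X$.
For a wide open subgroupoid $H$ we identify $C_r^*(\Sigma_H;H)$ with the closure of $C_c(\Sigma_H;H)$ in $A$, and we put
$$ A_H=\{a\in A\colon a(\gamma)=0\text{ for all }\gamma\notin H\}. $$
This is a C$^*$-algebra containing $C_r^*(\Sigma_H;H)$.
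\end{notation}

We will use two results from the literature repeatedly.

\begin{theorem}[{\cite[Theorems~3.3 and~4.4]{BEFPR}}]\label{thm: BEFPR}
Suppose that $D$ is a C$^*$-diagonal of $A$, and let $B$ be a C$^*$-algebra with $D\subseteq B\subseteq A$.
Then
$$ H=\{\gamma\in G\colon b(\gamma)\neq0\text{ for some }b\in B\} $$
is a wide open subgroupoid, and $C_r^*(\Sigma_H;H)\subseteq B\subseteq A_H$.
Moreover, $D$ is Cartan in $B$ if and only if $B=C_r^*(\Sigma_H;H)$.
\end{theorem}

\begin{theorem}[{cf.~\cite[Theorem~3.9.1 and Proposition~2.2.7]{BO}}]\label{thm: nuclear embedding}
Let $B\subseteq B(\cH)$ be an exact C$^*$-algebra containing the identity operator.
For every finite set $F\subseteq B$ and $\eps>0$ there are unital completely positive maps $\alpha\colon B\rightarrow M_k$ and $\beta\colon M_k\rightarrow B(\cH)$ with $\|\beta(\alpha(b))-b\|\leq\eps$ for $b\in F$.
\end{theorem}

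\section{Intermediate algebras and strongly faithful expectations}\label{sec: criterion}
By Theorem~\ref{thm: BEFPR}, the problem is to decide when $A_H=C_r^*(\Sigma_H;H)$ for all $H$.
We will do this for an arbitrary twist.
Multiplying by the indicator function of $H$ is contractive for the reduced norm, as in \cite[Lemma~3.8]{DGNRW}, but it destroys continuity if $H$ is not closed.
We therefore perform the multiplication in $A^{**}$.
The work lies in comparing the norm of $A^{**}$ with the reduced norm.

\begin{definition}
The expectation $E$ is \emph{strongly faithful} if for every positive $a\in A$ and $\eps>0$ there is $C>0$ such that $a\leq CE(a)+\eps1$ in the unitization of $A$.
\end{definition}

\begin{lemma}\label{lem: states}
The expectation $E$ is strongly faithful if and only if $\psi(E(a))=0$ implies $\psi(a)=0$, for all positive $a\in A$ and all positive functionals $\psi$ on $A$.
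\end{lemma}

\begin{proof}
Necessity is clear.
If no constant $C$ works for $a$ and $\eps$, then there are states $\psi_k$ with $\psi_k(a)>k\psi_k(E(a))+\eps$.
Any weak$^*$ cluster point $\psi$ satisfies $\psi(E(a))=0$ and $\psi(a)\geq\eps$.
\end{proof}

Integration against Radon measures identifies the bounded Borel functions on $X$ with a C$^*$-subalgebra of $D^{**}\subseteq A^{**}$.
By regularity, the indicator function $1_U$ of an open set is a weak$^*$ limit of elements of $C_c(U)$.
Similarly, for compact $K$, the projection $1_K$ is the weak$^*$ limit of the decreasing net of all $h\in C_c(X)$ with $1_K\leq h\leq 1$.
The normal extension $\ol\lambda\colon A^{**}\rightarrow B(\cH)$ of $\lambda$ satisfies $\ol\lambda(f)\delta_\gamma=f(r(\gamma))\delta_\gamma$.

Let $n\in\cN$ be supported in the open bisection $V$, and let $\theta=r\circ(s|_V)^{-1}$.
Then $fn=n(f\circ\theta)$ for each bounded Borel function $f$, where $f\circ\theta$ is extended by zero.
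Indeed, after applying an element of $A^*$, both sides are integrals of $f$ against Radon measures, and they agree for $f\in C_0(X)$.
It follows that
$$ \cB_0=\spn\{nf\colon n\in\cN,\ f\text{ a bounded Borel function on }X\} $$
is a $*$-subalgebra of $A^{**}$.
Its norm closure $\cB$ is a C$^*$-algebra containing $A$.

\begin{lemma}\label{lem: Lusin}
Let $c\in\cB$, let $\mu$ be a finite Radon measure on $X$, and let $\eps>0$.
There are a compact set $K\subseteq X$ and $a\in A$ with $\mu(X\setminus K)<\eps$ and $c1_K=a1_K$.
\end{lemma}

\begin{proof}
Write $c=\sum_kc_k$ with $c_k\in\cB_0$ and $\sum_k\|c_k\|<\infty$.
Only countably many Borel functions occur in the $c_k$.
By Lusin's theorem they all have continuous restrictions to some compact $K$ with $\mu(X\setminus K)<\eps$.
By Tietze's theorem there are $a_k\in A$ with $c_k1_K=a_k1_K$.

As $h\in C_c(X)$ decreases to $1_K$, the functions $\psi\mapsto\psi(a_kh^2a_k^*)$ decrease to $\psi(a_k1_Ka_k^*)\leq\|c_k\|^2$.
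They are continuous on the weak$^*$-compact set of positive contractive functionals.
Hence there is $h_k\in C_c(X)$, equal to $1$ on $K$, with $\|a_kh_k\|\leq\|c_k\|+2^{-k}$.
Take $a=\sum_ka_kh_k$.
\end{proof}

\begin{proposition}\label{prop: isometric}
If $E$ is strongly faithful, then $\ol\lambda$ is isometric on $\cB$.
\end{proposition}

\begin{proof}
Suppose $c\in\cB$ and $\ol\lambda(c)=0$.
Let $\psi$ be a state on $A$, extended normally to $A^{**}$, and let $\mu$ be the measure representing $\psi|_D$.
Given $\eps>0$, take $K$ and $a$ from Lemma~\ref{lem: Lusin}.
For $x\in K$ we have $\lambda(a)\delta_x=\ol\lambda(c)\delta_x=0$.
So $E(a^*a)$ vanishes on $K$, by \eqref{eq: entries}.
The positive functional $\psi(1_K\,\cdot\,1_K)$ therefore annihilates $E(a^*a)$, and by Lemma~\ref{lem: states} it annihilates $a^*a$.
Thus $\psi(1_Kc^*c1_K)=0$, which gives
$$ \psi(c^*c)\leq\|c\|^2\mu(X\setminus K)\leq\|c\|^2\eps. $$
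Since $\psi$ and $\eps$ were arbitrary, $c=0$.
An injective $*$-homomorphism of C$^*$-algebras is isometric.
\end{proof}

\begin{theorem}\label{thm: support}
For any twist $\Sigma\rightarrow G$, the expectation $E$ is strongly faithful if and only if $A_H=C_r^*(\Sigma_H;H)$ for every wide open subgroupoid $H\subseteq G$.
\end{theorem}

\begin{proof}
Suppose that $E$ is strongly faithful.
Fix $H$ and put $B=C_r^*(\Sigma_H;H)$.
The cosets $H\gamma$ partition $G$.
Let $P\colon B(\cH)\rightarrow B(\cH)$ be the compression to the block diagonal of this partition.
It is contractive, and $P(\lambda(a))=\lambda(a)$ for $a\in A_H$, by \eqref{eq: entries}.

Let $n\in\cN$ be supported in the open bisection $V$, and put $W=s(V\cap H)$.
Comparing matrix entries gives $P(\lambda(n))=\ol\lambda(n1_W)$.
Since $nh\in B$ for $h\in C_c(W)$, the element $n1_W$ lies in the weak$^*$ closure $B^{**}$ of $B$.
By linearity, for each $b\in C_c(\Sigma;G)$ there is $b'\in\cB\cap B^{**}$ with $\ol\lambda(b')=P(\lambda(b))$.
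For $a\in A_H$, the Hahn--Banach theorem and Proposition~\ref{prop: isometric} now give
$$ \operatorname{dist}(a,B)\leq\|a-b'\|=\|P(\lambda(a-b))\|\leq\|a-b\|. $$
The right side can be made arbitrarily small, so $a\in B$.

For the converse, let $a\geq0$ and let $\psi$ be a positive functional with $\psi(E(a))=0$.
Put $U=\{x\in X\colon E(a)(x)>0\}$.
Then $\psi$ vanishes on $C_0(U)$.
Consider the wide open subgroupoid
$$ H=X\cup\{\gamma\in G\colon r(\gamma),s(\gamma)\in U\}. $$
By \eqref{eq: entries} and the Cauchy--Schwarz inequality, $|a(\gamma)|^2\leq E(a)(r(\gamma))\,E(a)(s(\gamma))$.
So $a\in A_H$, and by hypothesis $a$ is a limit of elements $b\in C_c(\Sigma_H;H)$.
As $X$ is open and closed in $G$, each $b-E(b)$ has compact support in $H\setminus X$.
Hence $b-E(b)=(b-E(b))h$ for some $h\in C_c(U)$, and $\psi(b-E(b))=0$.
In the limit, $\psi(a)=\psi(E(a))=0$.
Now apply Lemma~\ref{lem: states}.
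\end{proof}

\begin{theorem}\label{thm: main}
Let $D$ be a C$^*$-diagonal of a C$^*$-algebra $A$, with conditional expectation $E$ and twist $\Sigma\rightarrow G$.
The following are equivalent.
\begin{enumerate}
\item The expectation $E$ is strongly faithful.
\item The map $H\mapsto C_r^*(\Sigma_H;H)$ is a bijection from the wide open subgroupoids of $G$ onto the C$^*$-algebras $B$ with $D\subseteq B\subseteq A$.
\item The algebra $D$ is a C$^*$-diagonal of every such $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
The subgroupoid which Theorem~\ref{thm: BEFPR} attaches to $C_r^*(\Sigma_H;H)$, and also to $A_H$, is $H$.
So the map in (ii) is always injective, and it is surjective exactly when $A_H=C_r^*(\Sigma_H;H)$ for all $H$.
Thus (i) and (ii) are equivalent by Theorem~\ref{thm: support}.
Unique extension of pure states passes from $A$ to $B$, so (ii) and (iii) are equivalent by the last part of Theorem~\ref{thm: BEFPR}.
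\end{proof}

\section{Exact C$^*$-algebras}\label{sec: exact}
For groups, Ozawa \cite{Oza} obtained positive definite kernels from exactness of the reduced C$^*$-algebra.
Anantharaman-Delaroche \cite{AD} extended this to inner amenable groupoids, but not every \'etale groupoid is inner amenable \cite{BK}.
The next lemma needs no such assumption, because we ask less of the kernel.
Its rows are uniformly summable, but we do not require continuity or controlled support.
Its use in Theorem~\ref{thm: exact} is in the spirit of operator norm localization \cite{Sako}.

\begin{lemma}\label{lem: kernel}
Suppose that $A$ is exact.
Let $Z\subseteq G$ be compact and let $0<\eps<1$.
There is a positive semidefinite kernel $\kappa\colon G\times G\rightarrow[0,1]$ such that
\begin{enumerate}
\item $\kappa(\gamma,\gamma)=1$ for all $\gamma$;
\item $\kappa(\gamma,\eta)\geq1-\eps$ whenever $s(\gamma)=s(\eta)$ and $\gamma\eta^{-1}\in Z$;
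\item $\sup_\eta\sum_\gamma\kappa(\gamma,\eta)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many contractions $n_i\in\cN$ so that at each point of $Z$ some $n_i$ has modulus $1$.
Apply Theorem~\ref{thm: nuclear embedding} to $\lambda(A)+\bC1$, the operators $T_i=\lambda(n_i)$, and the tolerance $\eps^2/8$.
By Stinespring's theorem, $\beta(T)=V^*(T\otimes1)V$ for an isometry $V\colon\cH\rightarrow\bC^k\otimes\cK$.
Put $\xi_\gamma=V\delta_\gamma$.
Let $\rho_\gamma$ be the density operator on $\cK$ defined by $\Tr(\rho_\gamma S)=\langle(1\otimes S)\xi_\gamma,\xi_\gamma\rangle$; it has rank at most $k$.
Define
$$ \kappa(\gamma,\eta)=\Tr(\rho_\gamma^{1/2}\rho_\eta^{1/2})^2. $$
This is the entrywise square of the real Gram matrix of a family of Hilbert--Schmidt unit vectors.
So it is positive semidefinite, takes values in $[0,1]$, and satisfies (i).

Suppose $\gamma\eta^{-1}\in Z$.
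By \eqref{eq: entries}, $|\langle(\alpha(T_i)\otimes1)\xi_\eta,\xi_\gamma\rangle|\geq1-\eps^2/8$ for some $i$.
The unit ball of $M_k$ is the convex hull of the unitaries.
Hence there is a unitary $u$ with $\operatorname{Re}\langle(u\otimes1)\xi_\eta,\xi_\gamma\rangle\geq1-\eps^2/8$, so that $\|(u\otimes1)\xi_\eta-\xi_\gamma\|\leq\eps/2$.
The vectors $(u\otimes1)\xi_\eta$ and $\xi_\eta$ give the same density operator on $\cK$.
By the Powers--St{\o}rmer inequality,
$$ \|\rho_\gamma^{1/2}-\rho_\eta^{1/2}\|_2^2\leq\|\rho_\gamma-\rho_\eta\|_1\leq\eps. $$
Thus $\Tr(\rho_\gamma^{1/2}\rho_\eta^{1/2})\geq1-\eps/2$, which gives (ii).

The $\xi_\gamma$ are orthonormal.
So for $\zeta\in\cK$, Bessel's inequality gives
$$ \sum_\gamma\langle\rho_\gamma\zeta,\zeta\rangle=\sum_{j=1}^k\sum_\gamma|\langle\xi_\gamma,e_j\otimes\zeta\rangle|^2\leq k\|\zeta\|^2. $$
As $\rho_\gamma^{1/2}\rho_\eta^{1/2}$ has rank at most $k$, we have $\kappa(\gamma,\eta)\leq k\|\rho_\gamma^{1/2}\rho_\eta^{1/2}\|_2^2=k\Tr(\rho_\gamma\rho_\eta)$.
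Hence $\sum_\gamma\kappa(\gamma,\eta)\leq k^2$.
\end{proof}

\begin{theorem}\label{thm: exact}
If $A=C_r^*(\Sigma;G)$ is exact, then $E$ is strongly faithful.
\end{theorem}

\begin{proof}
Let $a\geq0$ and $0<\eps<1$.
Choose $b_1,\ldots,b_p\in\cN$ with $\|a-\sum_ib_i\|\leq\eps$.
Apply Lemma~\ref{lem: kernel} to the union of their supports, with $\eps'=\eps/(1+\sum_i\|b_i\|)$ in place of $\eps$.
Schur multiplication by $\kappa$ is a unital completely positive map $m_\kappa$ on $B(\cH)$.
The matrix of $\lambda(b_i)$ has at most one non-zero entry in each row and column.
Therefore $\|m_\kappa(\lambda(b_i))-\lambda(b_i)\|\leq\eps'\|b_i\|$, and so
$$ \|m_\kappa(\lambda(a))-\lambda(a)\|\leq3\eps. $$
Let $C$ be the supremum in Lemma~\ref{lem: kernel}(iii).
By the Schur test, the matrix $CI-\kappa$ is positive semidefinite.
So is its Schur product with $\lambda(a)$.
By \eqref{eq: entries} this says that $m_\kappa(\lambda(a))\leq C\lambda(E(a))$.
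Hence $a\leq CE(a)+3\eps1$.
\end{proof}

Combining Theorems~\ref{thm: main} and~\ref{thm: exact} gives the following.

\begin{corollary}\label{cor: exact}
The Galois correspondence holds for every C$^*$-diagonal $D$ of an exact C$^*$-algebra $A$.
In particular, $D$ is a C$^*$-diagonal of every C$^*$-algebra between $D$ and $A$.
\end{corollary}

We also obtain a consequence for ideals, again without inner amenability.

\begin{corollary}
If $C_r^*(G)$ is exact, then $G$ is inner exact.
That is, for each open invariant $U\subseteq X$, the kernel of $C_r^*(G)\rightarrow C_r^*(G|_{X\setminus U})$ is $C_r^*(G|_U)$.
\end{corollary}

\begin{proof}
If $a$ is in the kernel, then $E(a^*a)\in C_0(U)$.
Let $(h_i)$ be an approximate identity for $C_0(U)$.
The inequalities $a^*a\leq CE(a^*a)+\eps1$ show that $\|a-ah_i\|\rightarrow0$, and $ah_i\in C_r^*(G|_U)$.
\end{proof}

Strong faithfulness cannot be replaced by exactness in Theorem~\ref{thm: main}.

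\begin{example}\label{ex: nonexact}
Let $F$ be the free group on two generators.
Let $(N_k)$ be a decreasing sequence of finite-index normal subgroups with trivial intersection, and put $Y=\varprojlim F/N_k$.
The action on $Y$ is free and minimal, so $B=C(Y)\cpr_rF$ is simple and exact, with C$^*$-diagonal $C(Y)$.

By \cite[Theorem~5]{BC}, a finitely generated free group has permutation representations whose tensor squares, restricted to the orthogonal complement of two invariant symmetric tensors, converge strongly to the regular representation.
Restrict further to the antisymmetric tensors.
For each $k$ this gives representations $\rho_m$ of $N_k$ by signed permutation matrices, with $\limsup_m\|\rho_m(x)\|\leq\|x\|_{C_r^*(N_k)}$ for $x\in\bC N_k$.
These define a $*$-homomorphism on $C_r^*(N_k)$, so the inequality persists for matrices over $\bC N_k$.
Recall that $C(F/N_k)\cpr_rF\cong M_{[F:N_k]}(C_r^*(N_k))$.
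Inducing to $F$ and using a diagonal argument, we obtain covariant representations $\pi_k$ of $(C(F/N_k),F)$ on $\bC^{d_k}$ with two properties.
First, functions act diagonally and $F$ acts by signed permutation matrices.
Second, $\limsup_k\|\pi_k(b)\|\leq\|b\|_B$ for each finite sum $b=\sum f_gu_g$ with locally constant coefficients.

Put $J=\bigoplus M_{d_k}$.
The $\pi_k$ define a unital embedding of $B$ in $(\prod M_{d_k})/J$.
Let $A\subseteq\prod M_{d_k}$ be the preimage of $B$, and let $D$ be the algebra of diagonal elements of $A$.
The matrix $\pi_k(fu_g)$ has zero diagonal when $g\notin N_k$.
So compression to the diagonal is a faithful expectation $E\colon A\rightarrow D$, and it induces the usual expectation $B\rightarrow C(Y)$.
The algebra $D$ is maximal abelian, and it is normalized by the matrix units of $J$ and by the lifts of the $u_g$.
A pure state of $D$ is either supported on a minimal projection of $A$ or vanishes on $D\cap J$.
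In the second case all its extensions factor through $B$.
Hence $D$ is a C$^*$-diagonal of $A$.

Let $a=(a_k)\geq0$ and $\eps>0$.
Theorem~\ref{thm: exact}, applied to $B$, gives $C$ with $a_k\leq CE(a_k)+\eps1$ for all large $k$.
Also $a_k\leq d_kE(a_k)$ for every $k$.
So $E$ is strongly faithful, and the Galois correspondence holds.

However, $A$ is not exact.
If it were, the quotient of $A\otimes_{\min}A$ by $A\otimes J+J\otimes A$ would be $B\otimes_{\min}B$.
Along a free ultrafilter, the formula $a\otimes a'\mapsto\lim_kd_k^{-1}\Tr(a_k(a_k')^{T})$ defines a state on $A\otimes_{\min}A$ which vanishes on this ideal.
The induced state takes the value $1$ at every $u_g\otimes u_g$.
This contradicts the non-amenability of $F$.
\end{example}

\section{Crossed Products}
Let a discrete group $\Gamma$ act freely on a compact Hausdorff space $X$.
Then $C(X)$ is a C$^*$-diagonal of $C(X)\cpr_r\Gamma$, and its twist is the trivial twist over the transformation groupoid $\Gamma\times X$.
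One such action is the translation action on $\beta\Gamma$ \cite{Ell}.

\begin{theorem}\label{thm: groups}
For a discrete group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item The group $\Gamma$ is exact.
\item The Galois correspondence holds for $C(X)\subseteq C(X)\cpr_r\Gamma$ whenever $\Gamma$ acts freely on a compact Hausdorff space $X$.
\item The Galois correspondence holds for $\ell^\infty(\Gamma)\subseteq\ell^\infty(\Gamma)\cpr_r\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\Gamma$ is exact, then so is $C(X)\cpr_r\Gamma$ \cite[Theorem~10.2.9]{BO}.
Thus (i) implies (ii) by Corollary~\ref{cor: exact}, and (iii) is a special case of (ii).

Suppose that $\Gamma$ is not exact.
It has a countable subgroup $\Gamma_0$ which is not exact, and so does not have property~A \cite{Oza}.
Roe and Willett \cite{RW} showed that the uniform Roe algebra $\ell^\infty(\Gamma_0)\cpr_r\Gamma_0\subseteq B(\ell^2(\Gamma_0))$ then contains a non-compact \emph{ghost}, that is, a non-compact operator whose matrix entries tend to zero at infinity.
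The ghosts form an ideal, so there is a positive non-compact ghost $a$.
The operator $E(a)$ is compact.
Hence $a\leq CE(a)+\eps1$ fails for every $C$ once $\eps$ is less than the essential norm of $a$.
The algebra $\ell^\infty(\Gamma_0)\cpr_r\Gamma_0$ embeds in $\ell^\infty(\Gamma)\cpr_r\Gamma$ compatibly with the expectations.
So (iii) fails, by Theorem~\ref{thm: main}.
\end{proof}

Groups with the approximation property are exact \cite[Section~12.4]{BO}, and so are all linear groups \cite{GHW}.
Theorem~\ref{thm: groups} therefore extends \cite[Corollary~5.8]{BEFPR}, and it applies to $\SL_n(\bZ)$ for every $n$.

The ghosts above form a proper ideal, but ideals are not the real obstruction.

\begin{example}\label{ex: simple}
Let $\Gamma_0$ be a countable non-exact group \cite{Osa}, and let $a$ be as in the last proof.
Then $a\in C(Y)\cpr_r\Gamma_0$, where $C(Y)\subseteq\ell^\infty(\Gamma_0)$ is a unital invariant subalgebra generated by countably many projections.
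After taking a product with a trivial action, we may assume that $Y$ is a Cantor set.
Extend the action to $\Gamma=\Gamma_0*\bZ$ by letting $\bZ$ act minimally on $Y$.
Choose a free action of $\Gamma$ on a Cantor set $Y'$ \cite{HM}, and a minimal closed invariant set $X\subseteq Y\times Y'$.

The action on $X$ is free and minimal, and $X$ maps onto $Y$.
So $A=C(X)\cpr_r\Gamma$ contains $C(Y)\cpr_r\Gamma_0$, compatibly with the expectations, and $E$ is not strongly faithful.
Thus the Galois correspondence fails, although $A$ is unital, separable and simple \cite{AS}.
The groupoid $\Gamma\times X$ is minimal, so inner exactness is not sufficient either.
\end{example}

\section{Bimodules}
Let $\Lambda$ be a discrete group.
We regard elements of $C_r^*(\Lambda)$ as functions on $\Lambda$, and $\|\cdot\|$ always denotes the reduced norm.
The Fourier algebra $A(\Lambda)$, with norm $\|\cdot\|_A$, is the predual of the group von Neumann algebra.
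The pairing is $\langle f,\phi\rangle=\sum_gf(g)\phi(g)$ for finitely supported $f$.
Juxtaposition denotes convolution, and a dot denotes the pointwise product of functions.

The indicator function of a coset of a finite subgroup has norm $1$ in $A(\Lambda)$.
If $f$ is supported on a coset of a finite abelian subgroup $C$, we may view it as a function on $C$, with normalized Fourier coefficients $\hat f(\chi)$.
Then
\begin{equation}\label{eq: abelian}
\|f\|_A=\sum_\chi|\hat f(\chi)|,\qquad\|f\|=|C|\max_\chi|\hat f(\chi)|.
\end{equation}

Our goal is to find $a\in C_r^*(\Lambda)$ and $\phi\in A(\Lambda)$ with $a\cdot\phi=0$ and $\langle a,\phi\rangle=1$.
We first move a probability measure off to infinity by a sequence of very small moves.
To each move we attach a small element of $C_r^*(\Lambda)$ and a small element of $A(\Lambda)$, and we add these up.
A final correction makes the supports of the two sums disjoint.
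The first stage, Lemmas~\ref{lem: Heisenberg} and~\ref{lem: chain}, adapts known ideas.
The basic estimate is of the kind used by Lafforgue and de la Salle \cite{LdlS}, and the passage through the six Heisenberg subgroups of $\SL_3$ follows Oppenheim \cite{Opp}.
We have not tried to optimize any constants.

\begin{notation}
Let $R=\bF_2[t]$.
Let $P_n\subseteq R$ be the set of polynomials of degree less than $n$, and put $Q_n=t^n+P_n$.
Let $N=2^{41}$ and $\Gamma=\SL_3(R)$.
Let $M^+$ and $M^-$ be two copies of the additive group of $3\times N$ matrices over $R$, and put
$$ \Lambda_0=(M^+\oplus M^-)\cpr\Gamma,\qquad\Lambda=\Lambda_0\times\Lambda_0. $$
We write $q\colon\Lambda_0\rightarrow\Gamma$ for the quotient map.
We realize $\Lambda_0$ as a group of block upper triangular matrices in $\SL_{3+2N}(R)$.
The index set is $\{1,2,3\}\sqcup I^+\sqcup I^-$, where $I^\pm$ indexes the columns of $M^\pm$.

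Put $I_1=\{1\}\cup I^-$, $I_2=\{2\}$ and $I_3=\{3\}\cup I^+$.
For distinct $i,j\in\{1,2,3\}$ and $v\in R^{I_j}$, let $x_{ij}(v)=1+\sum_{l\in I_j}v_lE_{il}$, where the $E_{il}$ are matrix units.
For a finite set $V\subseteq R$, let $y_{ij}(V)$ be the uniform probability measure on $x_{ij}(V^{I_j})$.
\end{notation}

Each $x_{ij}$ is a homomorphism.
If $\{i,j,k\}=\{1,2,3\}$, then the image of $x_{ik}$ commutes with the images of $x_{ij}$ and $x_{jk}$, and
\begin{equation}\label{eq: commutator}
x_{ij}(v)x_{jk}(w)=x_{jk}(w)x_{ij}(v)x_{ik}(v_jw).
\end{equation}

\begin{lemma}\label{lem: Heisenberg}
Let $V$ and $W$ be cosets of $P_b$ and $P_{b'}$.
Let $c<c'$, and let $Z,Z'\subseteq P_{c'}$ be non-empty unions of cosets of $P_c$.
Put $\rho=\min\{c+1,b,b',b+b'-c'\}$.
Then
$$ \big\|y_{ij}(V)\big(y_{ik}(Z)-y_{ik}(Z')\big)y_{jk}(W)\big\|\leq2^{1-\rho/2}, $$
and the same holds with the three factors in the reverse order.
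\end{lemma}

\begin{proof}
The reversed product is the adjoint.
Translating on the left and right, we may assume that $V=P_b$ and $W=P_{b'}$.
The product is then supported in a finite group whose centre contains $x_{ik}(P_{b+b'+c'}^{I_k})$.
Let $\pi$ be an irreducible representation of this group, and let $\chi$ be the resulting character of $P_{b+b'+c'}^{I_k}$.
The middle factor acts by a scalar of modulus at most $2$.
This scalar is zero unless $\chi$ is trivial on $P_c^{I_k}$ and non-trivial on $P_{c'}^{I_k}$.
So we may assume that there are $l\in I_k$ and $c\leq h<c'$ such that $\chi(t^he_l)=-1$, and $\chi(t^{h'}e_l)=1$ for $h'<h$.

Consider the $\bF_2$-bilinear form on $P_b\times P_{b'}^{I_k}$ given by $(f,w)\mapsto\chi(fw)$.
On the pairs $(t^i,t^{i'}e_l)$ it is trivial when $i+i'<h$ and non-trivial when $i+i'=h$.
Its rank is therefore at least the number of solutions of $i+i'=h$ with $0\leq i<b$ and $0\leq i'<b'$.
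This number is at least $\min\{h+1,b,b',b+b'-1-h\}\geq\rho$.

Let $e$ and $e'$ be the projections which are the images of the outer factors under $\pi$.
By \eqref{eq: commutator}, $e\pi(x_{jk}(w))e=0$ unless $\chi(fw)=1$ for all $f\in P_b$.
The proportion of such $w$ is at most $2^{-\rho}$.
Hence $\|ee'\|^2=\|ee'e\|\leq2^{-\rho}$.
\end{proof}

Write $(y_1,\ldots,y_6)=(y_{12},y_{13},y_{23},y_{21},y_{31},y_{32})$.
Any three cyclically consecutive terms are of the form in Lemma~\ref{lem: Heisenberg}, or its reverse.
Define
$$ \nu_n=y_1(Q_n)\,y_2(P_{2n})\,y_3(P_n)\,y_4(P_n)\,y_5(P_{2n})\,y_6(Q_n), $$
and put $\Omega_n=\supp\nu_n$ and $\Gamma_n=q(\Omega_n)$.

Multiplying elements of the six corresponding root subgroups of $\Gamma$ gives an injective map $R^6\rightarrow\Gamma$.
This is so for the order $1,2,3,4,5,6$ and for the order $3,2,1,6,5,4$.
In both cases the product is $u^+u^-$ with $u^\pm$ upper and lower unitriangular, and parameters $1$ and $6$ are the entries $u^+_{12}$ and $u^-_{32}$.
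On $\Gamma_n$ these two parameters have degree exactly $n$.
So the sets $\Omega_n$ are pairwise disjoint, and $|\Gamma_n|=2^{8n}$.

Let $M_n^+\subseteq M^+$ consist of the matrices whose three rows have entries in $P_{2n}$, $P_n$ and $\{0\}$, respectively.
Define $M_n^-\subseteq M^-$ in the same way using $\{0\}$, $P_n$ and $P_{2n}$.
These groups are normalized by $x_{12}(Q_n)$ and $x_{32}(Q_n)$, respectively.
It follows that $\nu_n$ is the uniform probability measure on
\begin{equation}\label{eq: Omega}
\Omega_n=\bigsqcup_{\gamma\in\Gamma_n}M_n^+\gamma M_n^-.
\end{equation}
Each $M_n^+\gamma M_n^-$ is a coset of the abelian group $M_n^+\oplus\gamma M_n^-\gamma^{-1}$.
Finally, let $C_n\subseteq M^+$ consist of the matrices with first row in $P_n^N$ and other rows zero.
The measure $\nu_n$ is invariant under left translation by $C_{2n}$.

\begin{lemma}\label{lem: chain}
For $n\geq4$ we can write $\nu_n-\nu_{n+1}=\sum_{p=1}^8\tau_{n,p}$, where each $\tau=\tau_{n,p}$ is a difference of two finitely supported, left $C_{2n}$-invariant probability measures.
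The support of $\tau$ is covered by $k$ pairwise disjoint sets $B$, called its \emph{blocks}, such that
\begin{enumerate}
\item $k$ is a power of $2$, and $k\leq2^{6n+6}$;
\item each $B$ is a coset of a finite subgroup of $\Lambda_0$, and $C_{2n}B=B$;
\item $B\cap\Omega_{n'}=\emptyset$ for $n'\geq n+2$;
\item $\|\tau\cdot1_B\|\leq2^{2-n/2}/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Starting from $\nu_n$, change one factor at a time, as follows:
$$
\begin{array}{lll}
y_3\colon P_n\rightarrow P_{2n},\quad&y_2\colon P_{2n}\rightarrow P_{2n+2},\quad&y_3\colon P_{2n}\rightarrow P_{n+1},\\
y_4\colon P_n\rightarrow P_{2n},&y_5\colon P_{2n}\rightarrow P_{2n+2},&y_4\colon P_{2n}\rightarrow P_{n+1}.
\end{array}
$$
We arrive at $y_1(Q_n)y_2(P_{2n+2})y_3(P_{n+1})y_4(P_{n+1})y_5(P_{2n+2})y_6(Q_n)$.
By \eqref{eq: commutator}, this product is unchanged if the factors are taken in the order $3,2,1,6,5,4$.
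The same is true with $Q_{n+1}$ in place of $Q_n$.
In the new order, make the changes $y_1\colon Q_n\rightarrow Q_{n+1}$ and then $y_6\colon Q_n\rightarrow Q_{n+1}$.
The result is $\nu_{n+1}$.
Let $\tau_{n,p}$ be the product before the $p$th change minus the product after it.
Every product is left $C_{2n}$-invariant, because $y_2$ commutes with $y_1$ and $y_3$.

In each change the altered factor has a neighbour on both sides.
So $\tau=LhL'$, where $h$ is as in Lemma~\ref{lem: Heisenberg}, and $L,L'$ are the products of the remaining three factors to its left and right.
The successive values of $\rho$ are $n$, $n-2$, $n$, $n+1$, $n-2$, $n+1$, $n$, $n+1$.
Hence $\|h\|\leq2^{2-n/2}$.

Let $H\subseteq\Gamma$ be the following finite subgroup of the Heisenberg group corresponding to $h$.
Its central parameter ranges over $P_{4n+4}$.
Each outer parameter ranges over $P_{n+2}$ if its index is $1$ or $6$, and over $P_{2n+2}$ otherwise.
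Then $q(\supp h)\subseteq H$.
By injectivity of the parametrization, the images of $L$ and $L'$ under $q$ are uniform on their supports.
For the same reason the sets $\gamma H\gamma'$, with $\gamma\in q(\supp L)$ and $\gamma'\in q(\supp L')$, are pairwise disjoint.
Their number $k$ satisfies (i).
The restriction of $\tau$ to $q^{-1}(\gamma H\gamma')$ is $L_\gamma hL'_{\gamma'}$, where $L_\gamma$ and $L'_{\gamma'}$ are the restrictions of $L$ and $L'$ to the fibres over $\gamma$ and $\gamma'$.
The product of their masses is $1/k$, so this restriction has norm at most $\|h\|/k$.

The set $q^{-1}(\gamma H\gamma')$ is a right coset of the locally finite group $q^{-1}(\gamma H\gamma^{-1})$.
So it contains a right coset $B$ of a finite subgroup containing $C_{2n}$, such that $B$ contains the support of $L_\gamma hL'_{\gamma'}$.
This gives (ii) and (iv).
At least one of the parameters $1$ and $6$ is not the central one in $H$, and that parameter lies in $P_{n+2}$ throughout $\gamma H\gamma'$.
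This gives (iii).
\end{proof}

The next lemma will be used to separate supports.
Put $\theta=2^{31}$ and $\ell=2\theta$.

\begin{lemma}\label{lem: cube}
There is a constant $c_0$ with the following property.
Let $I$ be a set with at most $16$ elements, let $\beta>0$, and let $\beta_m\in\{\beta,\theta\beta\}$ for $m\in I$.
Let $\alpha_m$ be real numbers with $\sum_m\alpha_m\beta_m=0$.
Consider variables $\omega_{m,i}\in\{\pm1\}$, for $m\in I$ and $1\leq i\leq\ell$, and put $\sigma_m=\sum_i\omega_{m,i}$.
Then there is a linear combination $\Theta$ of square-free monomials of degree at least $2$ such that
$$ \Big(\sum_m\alpha_m\sigma_m+\Theta\Big)\Big(\sum_m\beta_m\sigma_m\Big)=0 $$
identically.
The moduli of the coefficients of $\Theta$ sum to at most $c_0\max_m|\alpha_m|$.
\end{lemma}

\begin{proof}
We may assume that $\beta=1$.
For a vector $v=(v_m)$ of even integers with $|v_m|\leq\ell$, let $F_v$ be the indicator function of $\{\sigma_m=v_m\text{ for all }m\}$, normalized to have mean $1$.
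By symmetry,
$$ F_v=1+\ell^{-1}\sum_mv_m\sigma_m+(\text{terms of degree at least }2). $$
If $\sum_mv_m\beta_m=0$, then $(F_v-F_0)\sum_m\beta_m\sigma_m=0$.
The vectors $v=2(\beta_{m'}e_m-\beta_me_{m'})$ are of this kind, and they span the hyperplane orthogonal to $(\beta_m)$.
So some linear combination of the $F_v-F_0$, depending linearly on $(\alpha_m)$, has the form $\sum_m\alpha_m\sigma_m+\Theta$.
There are only finitely many possibilities for $|I|$ and $(\beta_m)$, so one constant $c_0$ suffices.
\end{proof}

\begin{theorem}\label{thm: synthesis}
There are $a\in C_r^*(\Lambda)$ and $\phi\in A(\Lambda)$ such that $a(g)\phi(g)=0$ for every $g\in\Lambda$, and $\langle a,\phi\rangle=1$.
\end{theorem}

\begin{proof}
\emph{Step 1: the moves.}
For $n\geq4$, let \emph{stage $2n$} consist of the eight functions $\tau_{n,p}\otimes\nu_n$ on $\Lambda$, and let \emph{stage $2n+1$} consist of the eight functions $\nu_{n+1}\otimes\tau_{n,p}$.
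We call these functions \emph{moves} and denote them by $\Delta_m$.
Each has sum $0$ and $\ell^1$-norm at most $2$.
The factor of $\Lambda$ carrying $\nu_n$ or $\nu_{n+1}$ is the \emph{idle} factor of the move.
The \emph{domain} of a move is the union of the sets $B\times\Omega_n$, respectively $\Omega_{n+1}\times B$, over the blocks $B$ of $\tau_{n,p}$.
Let $T^s$ be the union of the domains in stage $s$.

We claim that $T^s\cap T^{s'}=\emptyset$ if $|s-s'|\geq2$.
For stages of equal parity this holds because the $\Omega_n$ are disjoint.
If $T^{2n}$ meets $T^{2n'+1}$, then Lemma~\ref{lem: chain}(iii) gives $n'+1\leq n+1$ and $n\leq n'+1$, so the stages are consecutive.
In particular, $\sum_m\Delta_m$ is a finite sum at each point.
It telescopes:
\begin{equation}\label{eq: telescope}
\sum_m\Delta_m=\nu_4\otimes\nu_4.
\end{equation}

\emph{Step 2: the functions attached to a move.}
Fix a move $m$ in stage $2n$ or $2n+1$.
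Write it as $\tau\otimes\nu_{n'}$ with $n'\in\{n,n+1\}$; in odd stages the tensor factors below are to be interchanged.
Let $k$ be the number of blocks of $\tau$.
The number $K=k|\Gamma_{n'}|$ of pairs $j=(B,\gamma)$, with $B$ a block and $\gamma\in\Gamma_{n'}$, is a power of $2$ and is at most $2^{14n+14}$.
Put $\beta_m=\theta^{-n}$, and define the integer $r=r_m$ by
\begin{equation}\label{eq: r}
\beta_mK2^r=2^{-\lfloor n/4\rfloor}.
\end{equation}
Then $16n-14\leq r\leq31n$.

The coefficients of degree less than $n$ in the first row of $\xi\in M_{n'}^+$ give $Nn$ binary coordinates.
For $1\leq i\leq\ell$, choose $2r+1$ of these, say $z_0,\ldots,z_{2r}$, and put
$$ u_{m,i}(\xi)=(-1)^{z_0+z_1z_2+z_3z_4+\cdots+z_{2r-1}z_{2r}}. $$
Since $8\ell(62n+1)\leq Nn$, we can use disjoint sets of coordinates for all the pairs $(m,i)$ in one stage.
The function $u_{m,i}$ has mean zero.
It has $4^r$ non-zero Fourier coefficients, each of modulus $2^{-r}$.
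Let $U=\sum_iu_{m,i}$.

Next choose distinct characters $\chi_j$ of $P_{n'}^N$, one for each pair $j$.
This is possible because $K\leq2^{Nn'}$.
We view $\chi_j$ as a $\{\pm1\}$-valued character of $M_{n'}^+$, and of $M_{n'}^-$, through the second row.
For $j=(B,\gamma)$, let $w_j$ be the function supported on $M_{n'}^+\gamma M_{n'}^-$ which is given by $w_j(\xi\gamma\xi')=U(\xi)\chi_j(\xi)\chi_j(\xi')$.
Define
$$ \phi_m=\beta_m\sum_{j=(B,\gamma)}1_B\otimes w_j,\qquad
a_m=\frac1{\ell\beta_m}\sum_{j=(B,\gamma)}(\tau\cdot1_B)\otimes(w_j\cdot\nu_{n'}). $$
Both are supported in the domain of $m$.
By \eqref{eq: abelian}, $\|w_j\|_A\leq\ell2^r$.
So \eqref{eq: r} gives
\begin{equation}\label{eq: phi norm}
\|\phi_m\|_A\leq\beta_mK\ell2^r=\ell\,2^{-\lfloor n/4\rfloor}.
\end{equation}

By \eqref{eq: Omega}, $w_j\cdot\nu_{n'}=|\Gamma_{n'}|^{-1}f_j\gamma f_j'$.
Here $f_j=U\cdot\chi_j/|M_{n'}^+|$ is supported on $M_{n'}^+$, and $f_j'=\chi_j/|M_{n'}^-|$ is supported on $M_{n'}^-$.
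The $f_j'$ are mutually orthogonal projections, and $\|f_j\|\leq\ell2^{-r}$ by \eqref{eq: abelian}.
Since $U$ depends only on the first row, the $f_j$ have disjoint Fourier supports, and $f_j^*f_{j'}=0$ for $j\neq j'$.
Thus the summands of $a_m$ have orthogonal ranges and orthogonal initial spaces.
The norm of their sum is the largest of their norms.
By Lemma~\ref{lem: chain}(iv) and \eqref{eq: r},
\begin{equation}\label{eq: a norm}
\|a_m\|\leq\frac1{\ell\beta_m}\cdot\frac{2^{2-n/2}}{k}\cdot\frac{\ell2^{-r}}{|\Gamma_{n'}|}=\frac{2^{2-n/2}}{\beta_mK2^r}\leq2^{2-n/4}.
\end{equation}

\emph{Step 3: the corrections.}
Let $s\in\{2n,2n+1\}$.
The moves in stages $s-1$, $s$ and $s+1$ are invariant under left translation by $C_n\times C_n$, and so are the sets $B\times\Omega$ and $\Omega\times B$ which make up their domains.
Call the orbits of $C_n\times C_n$ in $T^s\setminus T^{s+1}$ the \emph{cells} of stage $s$.
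By Step~1, the cells of all stages partition $\bigcup_sT^s$.

Fix a cell $O$ of stage $s$, and let $I$ be the set of moves whose domain meets $O$.
These moves belong to stages $s-1$ and $s$, and their domains contain $O$.
So $|I|\leq16$, and $\beta_m\in\{\theta^{-n},\theta^{1-n}\}$ and $r_m\geq16n-30$ for $m\in I$.
For each $m\in I$, the function $\Delta_m$ is constant on $O$.
So are the pair $j$ and the sign $\chi_j(\xi)\chi_j(\xi')$ in the formula for $\phi_m$, because $C_n$ changes only the first row of $\xi$.
Let $\omega_{m,i}$ be the function on $O$ given by $u_{m,i}(\xi)$ times this sign, and let $\sigma_m=\sum_i\omega_{m,i}$.
Then, on $O$,
\begin{equation}\label{eq: on cell}
\phi_m=\beta_m\sigma_m,\qquad a_m=\alpha_m\sigma_m,\qquad\text{where }\alpha_m=\frac{\Delta_m|_O}{\ell\beta_m}.
\end{equation}
Consecutive stages have different idle factors.
Hence the $\omega_{m,i}$ depend on pairwise disjoint sets of coordinates of $O\cong C_n\times C_n$.
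They are therefore independent symmetric signs.
Moreover, every square-free monomial in them of degree at least $2$ has all its Fourier coefficients bounded by $2^{-2(16n-30)}$.

By \eqref{eq: telescope}, the finite set $\Omega_4\times\Omega_4$ is a union of cells.
For these cells put $e_O=0$.
On every other cell, \eqref{eq: telescope} gives $\sum_{m\in I}\alpha_m\beta_m=0$.
There we let $e_O$ be the function $\Theta((\omega_{m,i}))$ from Lemma~\ref{lem: cube}, extended by zero off $O$.
By \eqref{eq: abelian},
$$ \|e_O\|\leq c_0\,2^{60-32n}\,|O|\max_m|\alpha_m|\leq c_0\,2^{60-n}\sum_{m\in I}\|\Delta_m\cdot1_O\|_1. $$
Summing over the cells of stage $s$ gives
\begin{equation}\label{eq: e norm}
\sum_O\|e_O\|\leq32\,c_0\,2^{60-n}.
\end{equation}

\emph{Step 4: conclusion.}
By \eqref{eq: phi norm}, \eqref{eq: a norm} and \eqref{eq: e norm}, the series
$$ \phi=\sum_m\phi_m,\qquad a'=\sum_ma_m+\sum_Oe_O $$
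converge absolutely in $A(\Lambda)$ and $C_r^*(\Lambda)$, respectively.
By \eqref{eq: on cell} and Lemma~\ref{lem: cube}, $a'\cdot\phi$ vanishes outside $\Omega_4\times\Omega_4$.
On each cell $O$, distinct square-free monomials in the $\omega_{m,i}$ are orthogonal.
Hence
$$ \sum_{g\in O}e_O(g)\phi(g)=0,\qquad\sum_{g\in O}a_m(g)\phi(g)=\sum_{g\in O}\Delta_m(g)\quad\text{for every move }m. $$
Thus $\langle e_O,\phi\rangle=0$ and $\langle a_m,\phi\rangle=\sum_g\Delta_m(g)=0$.
By continuity, $\langle a',\phi\rangle=0$.

Let $a''$ be the restriction of $a'$ to the finite set $\Omega_4\times\Omega_4$.
The same two identities and \eqref{eq: telescope} show that $\langle a'',\phi\rangle=1$.
The element $a=a''-a'$ has the required properties.
\end{proof}

\begin{corollary}
The element $a$ is not in the weak$^*$-closed span of the group elements $g$ with $a(g)\neq0$.
The function $\phi$ is not in the closure of $\phi\cdot A(\Lambda)$.
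\end{corollary}

\begin{proof}
The functional $\phi$ vanishes at each such $g$, but not at $a$.
Likewise, $a$ annihilates $\phi\cdot\psi$ for finitely supported $\psi$, and hence for all $\psi\in A(\Lambda)$, but it does not annihilate $\phi$.
\end{proof}

The group $\Lambda$ is countable and linear, hence exact.
Reduction modulo powers of $t$ shows that it embeds densely in a compact metrizable group $X$.
The translation action on $X$ is free and minimal, and it preserves Haar measure $\mu$.

\begin{corollary}\label{cor: bimodules}
The C$^*$-algebra $C(X)\cpr_r\Lambda$ is separable, simple and exact, and the Galois correspondence holds for its C$^*$-diagonal $C(X)$.
However, it contains two distinct norm-closed $C(X)$-bimodules with the same support in $\Lambda\times X$.
Similarly, $L^\infty(X,\mu)\cpr\Lambda$ contains two distinct weak$^*$-closed bimodules over the Cartan subalgebra $L^\infty(X,\mu)$ with the same support.
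\end{corollary}

\begin{proof}
The first sentence follows from \cite{AS} and Theorem~\ref{thm: groups}.
Let $S=\{g\in\Lambda\colon a(g)\neq0\}$.
Let $M_{\min}$ be the closed span of $\{fu_g\colon f\in C(X),\ g\in S\}$, and let $M_{\max}$ be the set of elements whose Fourier coefficients vanish off $S$.
Both are closed bimodules with support $S\times X$, and $a\in M_{\max}$.
Compose $\phi$ with the trace-preserving expectation of $L^\infty(X,\mu)\cpr\Lambda$ onto the group von Neumann algebra.
This gives a normal functional $\Phi$ with $\Phi(fu_g)=\phi(g)\int f\,d\mu$.
It vanishes on $M_{\min}$, while $\Phi(a)=1$.
Since $\Phi$ is normal, the same argument applies to the weak$^*$-closed bimodules.
\end{proof}

\begin{remark}
Fourier series converge in the Bures topology \cite{Mer}, so the weak$^*$ closure of $M_{\min}$ is not Bures closed.
Thus the Bures topology cannot be replaced by the weak$^*$ topology in the spectral theorem of Cameron, Pitts and Zarikian \cite{CPZ}.

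Note also that $S\times X$ is both open and closed.
So \cite[Lemma~3.8]{DGNRW}, which concerns clopen subgroupoids, does not extend to arbitrary clopen sets in the way stated in \cite[Theorem~2.3]{FK}.
Multiplication by the indicator function of a subgroupoid is contractive, but for a general set it need not be bounded.
\end{remark}

\end{document}
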